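\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\title{The Growth of Simple Closed Geodesics in Hyperbolic Manifolds of Arbitrary Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a complete hyperbolic manifold, or any complete locally symmetric
manifold of negative curvature, whose fundamental group is neither elementary
nor Fuchsian. We prove, with no finiteness hypothesis, that the simple closed
geodesics of $M$ have the largest possible exponential growth rate, the
critical exponent. If $M$ is geometrically finite, or is a hyperbolic
3-manifold with finitely generated fundamental group, then all but an
exponentially small proportion of the closed geodesics through a compact set
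are simple. For infinitely generated groups the non-simple proportion need not
tend to zero.
\end{abstract}

\section{Introduction}

How many of the closed geodesics in a hyperbolic manifold are simple? On a
surface of finite type very few are. Their number grows at most polynomially
with the length \cite{BS}, and on the thrice-punctured sphere there are none.
Adams, Hass and Scott \cite{AHS} proved that a complete orientable hyperbolic
3-manifold with non-elementary fundamental group has at least one simple closed
geodesic, unless the group is the Fuchsian group of a thrice-punctured sphere.
Their theorem needs no finiteness hypothesis.

Later work has produced many more simple geodesics in restricted classes of
manifolds. Kuhlmann \cite{Ku} found infinitely many in each orientable cusped
3-manifold of finite volume, and Xia \cite{Xia} in each non-elementary
3-manifold with a virtually rank two cusp. Recently Luo and Markovi\'c
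\cite{LM} proved that almost all closed geodesics are simple in a closed
hyperbolic manifold of dimension at least three. Independently, Han and Yang
\cite{HY} showed that in finite volume the non-simple proportion is
exponentially small. The first proof uses the Liouville probability measure and
the second uses lattice point counts.

Here we return to the generality of \cite{AHS}, and also allow any dimension,
non-orientable manifolds, and all rank one symmetric spaces. Let $K$ be a
compact subset of $M$ whose interior meets a closed geodesic.
Theorem~\ref{main} shows that if $\pi_1(M)$ is neither elementary nor Fuchsian,
then
\begin{equation}\label{rate}
\lim_{L\to\infty}\frac1L\log\#\{\mbox{simple closed geodesics of length}\le L
\mbox{ meeting }K\}=\delta ,
\end{equation}
where $\delta>0$ is the critical exponent. This is optimal, since $\delta$ is
also the growth rate of all the closed geodesics meeting $K$. The theorem shows
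as well that the simple closed geodesics are dense among all closed geodesics.

One would like to say further that almost all closed geodesics meeting $K$ are
simple. Theorem~\ref{most} proves this, with an exponentially small error, for
all finitely generated groups in dimension three and for all geometrically
finite groups. It proves it without a rate whenever the
Bowen--Margulis--Sullivan measure is finite. Theorem~\ref{example} shows that
the statement is false for general hyperbolic 3-manifolds. We do not decide
whether it holds for all finitely generated groups in higher dimensions, or
whether the simple geodesics always form a positive proportion.

Throughout, $X$ is a rank one symmetric space with curvature at most $-1$, for
example $H^n$. The group $\Gamma$ is a discrete torsion-free group of
isometries, and $M=X/\Gamma$. A non-elementary group is {\em Fuchsian} if it
preserves a totally geodesic plane in $X$. Closed geodesics are oriented and
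primitive. We fix $o\in X$, put $|\gamma|=d(o,\gamma o)$, and write $K_\rho$
for the image in $M$ of the closed ball $B(o,\rho)$. The critical exponent of a
subgroup $H$ is
$\delta(H)=\limsup R^{-1}\log\#\{\gamma\in H:|\gamma|\le R\}$, and
$\delta=\delta(\Gamma)$. By volume comparison there is $h>0$ such that any ball
of radius $R$ contains $O(e^{hR})$ points of $\Gamma o$. We give $\partial X$
the visual metric $e^{-(\xi|\eta)}$, with Gromov products based at $o$.

The idea of the proof is that a self-intersection along a given loop forces the
endpoints of the geodesic to lie on an algebraic variety of bounded degree.
This observation, and the device of fixing one arc at a self-intersection while
varying the other, are in \cite{HY}, following \cite{CR}. Our
Lemma~\ref{form} is a version at infinity of the polynomial lemma of \cite{HY},
proved by the same dimension count. In place of lattice point estimates we use
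the fact that such a variety leaves a hole of definite size in the set of pairs
of limit points. (For related results on varieties and Patterson--Sullivan
measures see \cite{ELO}.) So whenever the two ends of the geodesic return to a
compact set, they have a definite chance of leaving the variety for good.

\section{Lines which meet their translates}

In this section $H$ is a subgroup of $\Gamma$ which is neither elementary nor
Fuchsian, and $\Lambda$ is its limit set. Recall that $H$ acts minimally on
$\Lambda$, and that the pairs $(\gamma^-,\gamma^+)$ of repelling and attracting
fixed points of its loxodromic elements are dense in $\Lambda\times\Lambda$.

The isometry group $G$ of $X$ is the real algebraic group of automorphisms of
its Lie algebra. Identifying boundary points with minimal parabolic
subalgebras, we regard $\partial X$ as an analytic submanifold of a projective
space $P(V)$ on which $G$ acts linearly. (For $H^n$ one may instead use
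$V=\mathbb R^{n,1}$.) A {\em form of degree $\nu$} is a real polynomial on
$V\times V$ which is homogeneous of degree $2\nu$ in each variable. By
evaluating on unit vectors we regard it as an analytic function on
$P(V)\times P(V)$. The group $G\times G$ permutes the zero sets of the forms of
a given degree.

\begin{lem}\label{dense}
There is an $H$-invariant totally geodesic subspace $Y$ of dimension at least
three such that any form vanishing on a non-empty open subset of
$\Lambda\times\Lambda$ vanishes on $\partial Y\times\partial Y$.
\end{lem}

{\bf Proof:} Let $\bar H$ be the Zariski closure of $H$. A non-trivial
unipotent subgroup of $G$ fixes exactly one point of $\partial X$, and its
normalizer fixes this point too. As $H$ is non-elementary, $\bar H$ is
therefore reductive. By Mostow's theorem \cite{Mo}, it is invariant under the
Cartan involution at some point $x$. Hence $Y=\bar Hx$ is totally geodesic, and
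$\bar H$ contains the transvections along the geodesics of $Y$. We have
$\Lambda\subset\partial Y$, and $\dim Y\ge3$ by the hypothesis on $H$. Since
$Y$ has rank one, $\bar H$ is transitive on $\partial Y$. So the Zariski
closure of $\Lambda\times\Lambda$ contains $\partial Y\times\partial Y$.

Suppose that $f$ vanishes on a non-empty open subset of
$\Lambda\times\Lambda$. Finitely many $H\times H$-translates of this subset
cover $\Lambda\times\Lambda$. The product of the corresponding translates of
$f$ then vanishes on the connected analytic manifold
$\partial Y\times\partial Y$. So one factor vanishes there, and hence $f$ does.
\done

For $g\in\Gamma$, $g\ne1$, let $Z_g\subset\partial X\times\partial X$ be the
set of pairs of ends of lines which contain both $x$ and $gx$ for some
$x\in X$. The ends of any lift of a non-simple closed geodesic lie in some
$Z_g$.

\begin{lem}\label{form}
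There is $\nu$ such that, for every $g\ne1$ in $\Gamma$, some form of degree
$\nu$ vanishes on $Z_g\cap(\partial Y\times\partial Y)$ but not on all of
$\partial Y\times\partial Y$.
\end{lem}

{\bf Proof:} Fix a line through $o$, with ends $\xi_0,\eta_0$ and group of
transvections $A$. Then $(\xi,\eta)\in Z_g$ if and only if there is $k\in G$
with $(\xi,\eta)=(k\xi_0,k\eta_0)$ and $k^{-1}gk\in AG_o$, where $G_o$ is the
stabilizer of $o$. This condition is semialgebraic in $(g,\xi,\eta)$. By the
Tarski--Seidenberg theorem, membership in $Z_g$ is decided by the signs of a
fixed finite list of forms whose coefficients depend on $g$. Given $g$, let $f$
be the product of those which are not identically zero on
$\partial Y\times\partial Y$. By analyticity $f$ is not identically zero there,
and the part of $Z_g\cap(\partial Y\times\partial Y)$ where $f\ne0$ is open in
$\partial Y\times\partial Y$.

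Now $g$ fixes no point of $X$, so the line through $x$ and $gx$ depends
smoothly on $x$. Thus $Z_g\cap(\partial Y\times\partial Y)$ is covered by two
smooth images of $Y$, one for each orientation. As $\dim Y<2\dim Y-2$, it has
empty interior in $\partial Y\times\partial Y$, and so $f$ vanishes on it. The
degree of $f$ is bounded, and we can raise it to a fixed value by multiplying
by squared norms. \done

Let $\ZZ$ be the family of zero sets in $\Lambda\times\Lambda$ of those forms
of degree $\nu$ which are not identically zero on $\Lambda\times\Lambda$. It is
invariant under $H\times H$. By Lemmas~\ref{dense} and~\ref{form}, each
$Z_g\cap(\Lambda\times\Lambda)$ is contained in a member of $\ZZ$, and we fix
one for each $g$.

\begin{lem}\label{hole}
Let $U,U'$ be non-empty open subsets of $\Lambda$. There is $\epsilon>0$ such
that each $Z\in\ZZ$ is disjoint from $B(\xi,\epsilon)\times B(\eta,\epsilon)$
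for some $(\xi,\eta)\in U\times U'$.
\end{lem}

{\bf Proof:} The restrictions to $\Lambda\times\Lambda$ of the forms of degree
$\nu$ make up a finite-dimensional space. By Lemma~\ref{dense},
$\sup_{U\times U'}|f|$ is a norm on it. The unit sphere is compact, and hence
equicontinuous. Take for $(\xi,\eta)$ a point where $|f|>1/2$. \done

\section{The Main Result}

\begin{thm}\label{main}
Let $M=X/\Gamma$ be a complete locally symmetric manifold of negative
curvature. Exactly one of the following holds.
\begin{enumerate}
\item $\Gamma$ is elementary, and $M$ has at most one closed geodesic up to
orientation.
\item $\Gamma$ is Fuchsian, and all closed geodesics lie on one totally
geodesic surface. The number of simple ones of length at most $L$ contained in
a given compact set is bounded by a polynomial in $L$.
\item $\delta>0$, and for every $\alpha<\delta$ and every open set
$\Omega\subset T^1M$ containing a vector tangent to a closed geodesic, there is
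a compact subset of $M$ which contains, for all large $L$, at least
$e^{\alpha L}$ simple closed geodesics of length at most $L$ passing through
$\Omega$.
\end{enumerate}
\end{thm}

A closed geodesic of length at most $L$ meeting $K_\rho$ is represented by an
element with $|\gamma|\le L+2\rho$, so the third alternative gives
(\ref{rate}). In the second, existence of a simple closed geodesic is the
classical question for surfaces, so the theorem of \cite{AHS} is recovered. We
prove the third alternative inside any subgroup.

\begin{prop}\label{subgroup}
Let $H\le\Gamma$ be neither elementary nor Fuchsian, let $\alpha<\delta(H)$,
and let the open set $\Omega$ contain a vector tangent to the projected axis of
an element of $H$. Then the geodesics described in Theorem~\ref{main}(3) exist
in $M$, and can be taken to be represented by elements of $H$.
\end{prop}

{\bf Proof:} Choose disjoint closed discs $B^-,B^+\subset\partial X$ about the
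ends of the given axis, so small that every line from $B^-$ to $B^+$ projects
to a geodesic through $\Omega$. All these lines meet some ball $B(o,\rho)$.
Call $s\in H$ {\em admissible} if $sB^+\subset\inte B^+$ and
$s^{-1}B^-\subset\inte B^-$. Products of admissible elements are admissible. An
admissible element is loxodromic, with $s^\pm\in B^\pm$.

{\bf Step 1: An alphabet.} Apply Lemma~\ref{hole} with
$U=\Lambda\cap\inte B^-$ and $U'=\Lambda\cap\inte B^+$. Choose finitely many
loxodromic elements whose pairs of fixed points form an $\epsilon/2$-dense
subset of $U\times U'$. High powers of these form a finite set $S_0$ of
admissible elements such that
\begin{equation}\label{escape}
\mbox{each $Z\in\ZZ$ is disjoint from $s^{-1}B^-\times sB^+$ for some
$s\in S_0$.}
\end{equation}

We add many more letters by a construction which goes back to Bishop and Jones
\cite{BJ}; see also \cite{Me,Sk,Ya}. Choose a finite set $F\subset H$ such that
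the sets $a^{-1}\inte B^+$, $a\in F$, cover $\Lambda$, and so do the sets
$b\inte B^-$, $b\in F$. We claim that for all but finitely many $\gamma\in H$,
some $a\gamma b$ with $a,b\in F$ is admissible. Otherwise there are exceptions
$\gamma_k$ with $\gamma_ko\to\xi\in\Lambda$ and
$\gamma_k^{-1}o\to\eta\in\Lambda$. Choose $a,b$ with $a\xi\in\inte B^+$ and
$b^{-1}\eta\in\inte B^-$. Then $a\gamma_kb$ converges to $a\xi$ uniformly on
$B^+$, and its inverse converges to $b^{-1}\eta$ uniformly on $B^-$. So it is
admissible for large $k$, a contradiction.

Fix $\alpha<\alpha'<\delta(H)$. By the claim there are a constant $D$ and
arbitrarily large $N$ for which the set $S_N$ of admissible elements with
$N-D\le|s|\le N$ has at least $e^{\alpha'N}$ members. Take such an $N$ with
$N\ge\max_{s\in S_0}|s|$, and put $S=S_0\cup S_N$.

{\bf Step 2: Most words are simple.} Choose $s_1,\dots,s_n\in S$ independently
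and uniformly. Let $\gamma=s_1\cdots s_n$, with axis $\ell$. Extend the
sequence periodically, and define $p_i$ for $i\in\mathbb Z$ by $p_0=1$ and
$p_i=p_{i-1}s_i$. Each $p_i^{-1}\gamma p_i$ is admissible, so
\begin{equation}\label{ends}
(\gamma^-,\gamma^+)\in p_iB^-\times p_jB^+\quad\mbox{for all }i,j,
\end{equation}
and the point $x_i$ of $\ell$ nearest to $p_io$ is within $\rho$ of it. We have
$d(x_i,x_{i+1})\le N$ and $x_{i+n}=\gamma x_i$, so the segments
$[x_i,x_{i+1}]$ cover $\ell$. Thus the loop $\ell/\langle\gamma\rangle\to M$
has length at most $nN$, passes through $\Omega$, and lies in $K_R$, where
$R=\rho+N$.

Suppose that this loop is not injective. Then there are $g\ne1$ in $\Gamma$ and
$x\in[x_i,x_{i+1}]$ with $gx\in[x_j,x_{j+1}]$ and $0\le j-i\le n/2$. Cyclic
permutation preserves the distribution of the word, so at the cost of a factor
$n$ we may assume that $i=0$. Then $g=p_jg_0$ with $|g_0|\le2R$. Fix $j$ and
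$g_0$, and condition on $s_1,\dots,s_j$. This determines $g$, and hence a set
$Z\in\ZZ$ which must contain $(\gamma^-,\gamma^+)$.

Now reveal the pairs $(s_{n-k+1},s_{j+k})$ for
$k=1,\dots,\lfloor n/4\rfloor$. All these indices are distinct and greater than
$j$. Before the $k$th pair is revealed we know $p_{1-k}$ and $p_{j+k-1}$. Apply
(\ref{escape}) to $(p_{1-k}^{-1},p_{j+k-1}^{-1})Z$ to obtain $s\in S_0$. If
both new letters equal $s$, then $p_{-k}B^-\times p_{j+k}B^+$ misses $Z$, which
is incompatible with (\ref{ends}). Therefore the probability that the loop is
not injective is
$$
O\big(n^2(1-|S|^{-2})^{\lfloor n/4\rfloor}\big).
$$
For large $n$, at least half of the words give simple closed geodesics.

{\bf Step 3: Counting.} A closed geodesic of length at most $nN$ has $O(nN)$
lifts $\ell$ meeting $B(o,\rho)$. Suppose that $\ell$ and $p_{i-1}$ are known.
If $s_i\in S_N$, then $N-D-2\rho\le d(x_{i-1},x_i)\le N$, so $p_io$ lies in one
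of two known balls of radius $D+3\rho$. Hence there are at most $C$ choices for
$s_i$, with $C$ independent of $N$. The number of distinct simple closed
geodesics obtained is thus at least a constant times
$(e^{\alpha'N}/C)^n/n$. Choose $N$ so that $\alpha'N-\log C>\alpha N$, and take
$n=\lfloor L/N\rfloor$. \done

{\bf Proof of Theorem~\ref{main}:} The elementary case is standard. If $\Gamma$
is Fuchsian and preserves the plane $P$, then $P$ contains every axis. A
compact subset of $P/\Gamma$ lifts to a cover of finite type, where the
polynomial bound of \cite{BS} applies. In the remaining case $\delta>0$, as for
any non-elementary group, and Proposition~\ref{subgroup} applies with
$H=\Gamma$. Clearly the three alternatives exclude one another. \done

\section{The proportion of simple geodesics}

In this section $\Gamma$ is neither elementary nor Fuchsian, and we use
Section~2 with $H=\Gamma$. Let $\Gamma_\rho$ be the set of $\gamma$ for which
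some segment from $B(o,\rho)$ to $B(\gamma o,\rho)$ meets $\Gamma B(o,\rho)$
only inside these two balls. The manifold is {\em strongly positively
recurrent} if $\Gamma_\rho$ has growth exponent less than $\delta$ for all
large $\rho$. Geometrically finite locally symmetric manifolds have this
property \cite[Section 7.3.1]{ST1}.

\begin{thm}\label{most}
Let $K\subset M$ be a compact set whose interior meets a closed geodesic. Let
$\pi(L)$ be the proportion of non-simple geodesics among the closed geodesics
of length at most $L$ which meet $K$.
\begin{enumerate}
\item If $M$ is geometrically finite, or more generally strongly positively
recurrent, then $\pi(L)=O(e^{-\kappa L})$ for some $\kappa>0$.
\item The same holds if $M$ is a hyperbolic 3-manifold and either $\Gamma$ is
finitely generated or $\delta>2-1/42$.
\item If the Bowen--Margulis--Sullivan measure of $M$ is finite, then
$\pi(L)\to0$.
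\end{enumerate}
\end{thm}

For $Z\in\ZZ$, $r>0$ and $k\ge1$, let $P^k_r(Z)$ be the set of pairs
$(p,q)\in\Gamma\times\Gamma$ which admit the following {\em witness}: a point
$(\xi,\eta)\in Z$, times $0\le\tau_1<\dots<\tau_k$ with gaps greater than $2r$,
and pairs $(p_i,q_i)\in\Gamma\times\Gamma$ ending with $(p_k,q_k)=(p,q)$, such
that at time $\tau_i$ the rays $[o,\xi)$ and $[o,\eta)$ are within $r$ of
$p_io$ and $q_io$ respectively. Put
$$
\Sigma^k_r(Z)=\sum_{(p,q)\in P^k_r(Z)}e^{-\delta(|p|+|q|)}.
$$

\begin{lem}\label{sum}
For each $r$, the sum $\Sigma^1_r(Z)$ is bounded independently of $Z\in\ZZ$.
\end{lem}

{\bf Proof:} Patterson's construction (see \cite{Ro}) gives a probability
measure $\mu$ with support $\Lambda$ such that
$\mu(\gamma E)\ge e^{-\delta|\gamma|}\mu(E)$ for all $\gamma\in\Gamma$ and all
Borel sets $E$. Choose non-empty open sets $U_1,U_2\subset\Lambda$ and
$\epsilon>0$ such that the $\epsilon$-neighborhoods of $U_1$ and $U_2$ have
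disjoint closures. Shrink $\epsilon$ so that Lemma~\ref{hole} holds with
$2\epsilon$ for all four products $U_i\times U_j$. Since triangles are thin,
there is $r_1$ with the following property. For each $y\in X$ there is
$i=i(y)$ such that all rays from $y$ to the $\epsilon$-neighborhood of $U_i$
pass within $r_1$ of $o$.

Given $(p,q)\in P^1_r(Z)$, choose
$(\xi_0,\eta_0)\in U_{i(p^{-1}o)}\times U_{i(q^{-1}o)}$ such that
$B(\xi_0,2\epsilon)\times B(\eta_0,2\epsilon)$ misses $(p^{-1},q^{-1})Z$. Put
$$
W(p,q)=pB(\xi_0,\epsilon)\times qB(\eta_0,\epsilon).
$$
Its $\mu\times\mu$ measure is at least a constant times
$e^{-\delta(|p|+|q|)}$. So it suffices to show that these sets have uniformly
bounded overlap.

If $(\zeta,\zeta')\in W(p,q)$, the rays $[o,\zeta)$ and $[o,\zeta')$ pass
within $r_1$ of $po$ and $qo$. Suppose that $(\zeta,\zeta')$ also lies in
$W(p',q')$, where $|p'|\ge|p|+D$, and let $(\xi,\eta)\in Z$ belong to a witness
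for $(p',q')$. Both $[o,\zeta)$ and $[o,\xi)$ pass near $p'o$, so
$(\zeta|\xi)\ge|p'|-C$, with $C$ depending only on $r$ and $r_1$. Hence
$(p^{-1}\zeta|p^{-1}\xi)\ge D-C$. As $|q'|\ge|q|+D-4r$, we get in the same way
$(q^{-1}\zeta'|q^{-1}\eta)\ge D-4r-C$. For a large constant $D$ this puts
$(p^{-1}\xi,q^{-1}\eta)$ in $B(\xi_0,2\epsilon)\times B(\eta_0,2\epsilon)$, a
contradiction.

So for all pairs with $(\zeta,\zeta')\in W(p,q)$, the numbers $|p|$ and $|q|$
lie in one interval of length $D+4r$. As $po$ and $qo$ lie within $r_1$ of two
fixed rays, the number of such pairs is bounded. \done

We now pass to exponential decay by the argument of Khas'minskii's lemma
\cite{Kh}.

\begin{lem}\label{decay}
For each $r$ there are $C,\beta>0$ such that $\Sigma^k_r(Z)\le Ce^{-\beta k}$
for all $k$ and all $Z\in\ZZ$.
\end{lem}

{\bf Proof:} Fix a witness for each $(p,q)\in P^k_r(Z)$. Choosing $j$ of the
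indices $1,\dots,k-1$ cuts $(p,q)$, at the corresponding pairs $(p_i,q_i)$,
into a product $(x_0,y_0)\cdots(x_j,y_j)$. The $p_i$ are distinct, so the
sequence of factors determines both $(p,q)$ and the chosen indices. The
distance between asymptotic rays does not increase, so
$$
(x_l,y_l)\in P^1_{2r}\big(((x_0,y_0)\cdots(x_{l-1},y_{l-1}))^{-1}Z\big).
$$
Also $\sum_l(|x_l|+|y_l|)\le2\tau_k+4r(j+1)\le|p|+|q|+6r(j+1)$. Summing over
the factors from last to first, Lemma~\ref{sum} gives
$$
\binom{k-1}{j}\Sigma^k_r(Z)\le C_1^{j+1},
$$
with $C_1$ independent of $j$, $k$ and $Z$. Multiply by $(2C_1)^{-j}$ and sum
over $j$ to obtain $(1+1/(2C_1))^{k-1}\Sigma^k_r(Z)\le2C_1$. \done

\begin{prop}\label{recurrent}
Given $\rho_0,\theta>0$, there are $\epsilon,\kappa>0$ such that the following
holds for every $\rho$. The number of non-simple closed geodesics of length at
most $L$ which spend time at least $\theta L$ in $K_{\rho_0}$, and have no arc
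of length greater than $\epsilon L$ outside $K_\rho$, is
$O(e^{(\delta-\kappa)L})$.
\end{prop}

{\bf Proof:} Let $c$ be such a geodesic, of length $\lambda$. Let $\ell$ be a
lift, and let $\gamma\in\Gamma$ satisfy $\gamma\ell(t)=\ell(t+\lambda)$. A
self-intersection cuts $c$ into two arcs. We may parametrize so that
$g\ell(T)=\ell(\lambda)$, where $0<T<\lambda$ and $g\ne1$, and so that the arc
$\ell[0,T]$ spends time at least $\theta L/2$ over $K_{\rho_0}$.

Put $r=2\rho_0+2$, and let $I$ be the set of integers $m\in[0,T]$ with
$d(\ell(m),\Gamma o)\le r/2$. Then $|I|\ge\theta L/2$. The pairs in $I\times I$
have at most $2L+1$ different sums, so some $\sigma$ is the sum of at least
$\theta^2L/12$ of them. Hence there is $\theta'>0$, depending only on $\theta$
and $\rho_0$, such that for large $L$ we can find
$m_0<\dots<m_k\le\sigma/2$, with $k=\lceil\theta'L\rceil$ and gaps greater than
$2r$, for which all the $m_i$ and $\sigma-m_i$ lie in $I$. Choose orbit points
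$a_io$ and $b_io$ within $r/2$ of $\ell(m_i)$ and $\ell(\sigma-m_i)$. By
changing the lift we may assume that $b_0=1$. Put
$$
u=\gamma a_0,\qquad q=a_0^{-1}a_k,\qquad v=a_k^{-1}b_k,\qquad p=b_k .
$$
Then $\gamma=uqvp^{-1}$ and $|u|+|q|+|v|+|p|\le L+4r$.

The points $\ell(T)$ and $\ell(\lambda)$ lie on
$\ell[\sigma-m_0,\lambda+m_0]$, and hence within $r/2$ of $[o,uo]$. Some $g_1o$
is within $\epsilon L+\rho$ of $\ell(T)$. Both $g_1o$ and $gg_1o$ then lie
within $\epsilon L+\rho+r$ of $[o,uo]$. So for given $u$ there are
$O(L^2e^{2h\epsilon L})$ possibilities for $g$.

The ends $(\xi,\eta)$ of $\ell$ lie in the set $Z\in\ZZ$ attached to $g$. At
time $m_i-m_0$, the ray from $o$ to $\xi$ is within $r$ of $b_io$, and the ray
from $o$ to $u^{-1}\eta=a_0^{-1}\eta$ is within $r$ of $a_0^{-1}a_io$. Thus
$(p,q)\in P_r^k((1,u^{-1})Z)$. By Lemma~\ref{decay}, the number of
possibilities for $\gamma$ is at most a constant times
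$$
e^{\delta L}\Big(\sum_{|u|\le L+4r}e^{-\delta|u|}\Big)^2
L^2e^{2h\epsilon L}e^{-\beta\theta'L}.
$$
The sum is $e^{o(L)}$, by the definition of $\delta$. Take
$\epsilon=\beta\theta'/(4h)$ and $\kappa=\beta\theta'/3$. \done

In a degenerate 3-manifold a typical geodesic need not return to a compact set
so often. There we use a different estimate. Its division into shallow and deep
geodesics is analogous to that in \cite{HY}.

\begin{prop}\label{three}
If $X=H^3$, then $O(L^4e^{(2-1/42)L})$ non-simple closed geodesics of length at
most $L$ meet $K_\rho$.
\end{prop}

{\bf Proof:} It suffices to count the geodesics $c$ with length in $(L-1,L]$.
Choose a lift $\ell$ with $\ell(0)\in B(o,\rho)$, and let $\gamma$ be the
element of $\Gamma$ translating along it by the length of $c$. Put
$\epsilon=1/42$.

{\bf Case 1:} The injectivity radius along $c$ is at least $e^{-\epsilon L}$.
Then a ball of bounded radius contains $O(e^{3\epsilon L})$ points of the orbit
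of any point of $\ell$.

Cover $\partial X\times\partial X$ by finitely many products of two unit
squares in stereographic charts. Since $Y=X$, Lemma~\ref{form} shows that in
each such cube $Z_g$ lies in the zero set of a non-zero polynomial of bounded
degree. An {\em $(a,b)$-box} in a cube is a product of squares of sides
$e^{-a}$ and $e^{-b}$. Two of our lifts with ends in one $(a,b)$-box stay a
bounded distance apart for times in $[-a,b]$.

The time $0$ and the two times of a self-intersection cut $c$ into three arcs,
possibly degenerate. Discard the longest. We obtain integers $a,b\ge0$ with
$a+b\le2L/3+2$, and times $s,t\in[-a,b]$ with $g\ell(s)=\ell(t)$ for some
$g\ne1$. There are $O(L^2)$ choices of $(a,b)$, and $O(e^{2a+2b})$ boxes cover
the cubes. For a given box and given integer parts of $s$ and $t$, every
possible $g$ carries one fixed point of one of our lifts into a fixed ball of
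bounded radius. So each box gives $O(L^2e^{3\epsilon L})$ possibilities for
$g$.

Put $w=(L-a-b)/2\ge L/6-1$ and $n=\lceil e^w\rceil$, and cut the box into $n^4$
congruent boxes. A real hypersurface of bounded degree meets $O(n^3)$ of the
$n^4$ congruent subcubes of the unit cube, because its $t$-neighborhood in the
cube has volume $O(t)$ \cite{Wo}. Affine rescaling preserves degree, so $Z_g$
meets $O(n^3)$ of the small boxes. Each small box accounts for
$O(e^{3\epsilon L})$ elements $\gamma$, since $\gamma$ carries $\ell(-a-w)$ to
within $1$ of $\ell(b+w)$. As $2(a+b)+3w=2L-w$, the total is
$O(L^4e^{(2-1/6+6\epsilon)L})$, which is the required bound.

{\bf Case 2:} The injectivity radius is less than $e^{-\epsilon L}$ at some
point $x$ of $\ell$ between $\ell(0)$ and $\gamma\ell(0)$. Then a non-trivial
orientation preserving $g\in\Gamma$ moves $x$ by less than
$t=4e^{-\epsilon L}$. Taking $x$ as base point, $g$ is within $O(t)$ of a
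rotation. By Dirichlet's theorem some $g^j$ with $1\le j\le t^{-1/2}$ is within
$O(t^{1/2})$ of the identity. This element moves points at distance $R$ from
$x$ by $O(t^{1/2}e^R)$.

Consider the thin part of $H^3$ for the orientation preserving subgroup, with a
Margulis constant so small that $o$ lies outside it. Its components
$\mathcal T$ are disjoint horoballs and round tubes. We have just seen that $x$
has depth at least $\epsilon L/2-O(1)$ in one of them. Any segment from $o$ to
$B(\gamma o,1)$ passes within $\rho+1$ of $x$. So it meets one of the convex
sets $\mathcal T_D$ of points of depth at least $D$, where
$D=\epsilon L/2-O(1)$.

Let $y$ be the point of $\mathcal T_D$ nearest to $o$. By convexity, the shadow
of $\mathcal T_D$ from $o$ has area $O(e^{-2d(o,y)})$. Let $z\in[o,y]$ be at
distance $D-1$ from $y$. The open unit balls about the points $z$ lie in
distinct components, so they are disjoint. Hence $\sum e^{-2d(o,z)}=O(L)$,
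summing over the components with $d(o,y)\le L+2\rho+1$. The shadows of these
sets $\mathcal T_D$ therefore have total area $O(Le^{-2D})$. They cover the
shadows of the balls $B(\gamma o,1)$, which have bounded overlap and area
comparable to $e^{-2L}$. So there are $O(Le^{(2-\epsilon)L})$ elements
$\gamma$. \done

{\bf Proof of Theorem~\ref{most}:} By Theorem~\ref{main}, in the first two
parts it is enough to show that the non-simple geodesics meeting $K$ have
growth exponent less than $\delta$.

(1) Choose $\rho$ with $K\subset K_\rho$, and $0<s<\delta$, so that
$C=\sum_{a\in A}e^{-s|a|}$ is finite, where
$A=\Gamma_\rho\cup\{a:|a|\le2\rho+1\}$. Suppose that a closed geodesic of
length at most $L$ starts in $K_\rho$ and spends time less than $\theta L$ in
$K_{\rho+1}$. Divide it into unit intervals, and cut it at the first and last
visit to $K_\rho$ in each interval that has one. This represents it by a
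product of $m\le2\theta L+2$ elements $a_i\in A$, with
$\sum|a_i|\le L+2\rho m$. The number of such geodesics is at most
$$
\sum_{m\le2\theta L+2}e^{s(L+2\rho m)}C^m ,
$$
which has exponent less than $\delta$ if $\theta$ is small. Fix such a
$\theta$, and let $\epsilon$ be given by Proposition~\ref{recurrent} with
$\rho_0=\rho+1$.

A closed geodesic which meets $K_\rho$ and has an arc of length greater than
$\epsilon L$ outside it is represented by a product $aw$, with
$a\in\Gamma_\rho$, $|a|\ge\epsilon L-2\rho$ and $|a|+|w|\le L+4\rho$. There are
at most $e^{\delta L-(\delta-s)\epsilon L+o(L)}$ of these.
Proposition~\ref{recurrent} bounds the remaining non-simple geodesics.

(2) If $\delta>2-1/42$, use Proposition~\ref{three}. If $\Gamma$ is
geometrically finite, use (1). If it is finitely generated and geometrically
infinite, then an orientable cover of degree at most two is tame \cite{Ag,CG},
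and Canary's theorem \cite{Ca} gives $\lambda_0=0$, that is, $\delta=2$.

(3) The length spectrum is not arithmetic \cite{Ki}, so the geodesic flow is
topologically mixing on its non-wandering set \cite{Da}. Schapira and Tapie
\cite[Theorem 1.1]{ST2} prove that the number of closed geodesics of length at
most $L$ meeting $K$ is then asymptotic to $e^{\delta L}/(\delta L)$. They also
prove that the average of their normalized length measures converges, against
bounded continuous functions, to a probability measure. Let $m$ be its image in
$M$.

Given $\eta>0$, choose $\rho_0$ with $m(\inte K_{\rho_0})>1-\eta$. By Markov's
inequality, all but a proportion $2\eta+o(1)$ of our geodesics have length at
least $L/2$ and spend half of it in $K_{\rho_0}$. Let $\epsilon$ be given by
Proposition~\ref{recurrent} with $\theta=1/4$, and choose $\rho$ with
$m(\inte K_\rho)>1-\eta\epsilon$. At most a proportion $\eta+o(1)$ have an arc
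of length greater than $\epsilon L$ outside $K_\rho$. The proposition now gives
$\limsup\pi(L)\le3\eta$. \done

In a geometrically finite manifold one compact set meets every closed geodesic,
and the Bowen--Margulis--Sullivan measure is finite \cite{ST1}. So in that case
the total number of simple closed geodesics of length at most $L$ is asymptotic
to $e^{\delta L}/(\delta L)$.

\section{An infinitely generated example}

In this section we show that Theorem~\ref{most} cannot be extended to all the
manifolds of Theorem~\ref{main}(3).

\begin{thm}\label{example}
There are an orientable hyperbolic 3-manifold, with fundamental group neither
elementary nor Fuchsian, and a compact subset $K$ of it, for which
$\limsup\pi(L)>0$.
\end{thm}

{\bf Proof:} We build a Schottky group acting on the upper half-space. A
{\em letter} is a generator or its inverse. Each letter $x$ has a disc
$D_x\subset\mathbb C$ with center $c_x$ and radius $r_x=r_{x^{-1}}<1/2$, and
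acts by
$$
x(z)=c_x-r_x^2/(z-c_{x^{-1}}).
$$
We will arrange that for every letter $x$,
\begin{equation}\label{AB}
\sum_{y\ne x}\Big(\frac{2r_y}{|c_x-c_y|}\Big)^{1/4}\le\frac12
\qquad\mbox{and}\qquad 4r_x^{1/2}\le|c_x-c_y|^2\mbox{ for all }y\ne x .
\end{equation}
The discs are then disjoint, and by the ping-pong argument the group is
discrete and free.

Let $x_1\cdots x_n$ be a cyclically reduced word with translation length
$\lambda$, and read indices cyclically. The chain rule at the attracting fixed
point gives points $z_i\in D_{x_i}$ with
\begin{equation}\label{length}
e^{-\lambda}=\prod_i\frac{r_{x_i}^2}{|z_{i+1}-c_{x_i^{-1}}|^2}
\le\prod_i\frac{4r_{x_i}r_{x_{i+1}}}{|c_{x_{i+1}}-c_{x_i^{-1}}|^2}
=\prod_i\Big(\frac{2r_{x_{i+1}}}{|c_{x_{i+1}}-c_{x_i^{-1}}|}\Big)^2 .
\end{equation}
This has two consequences. By the first condition in (\ref{AB}), the sum of
$e^{-\lambda/8}$ over the cyclically reduced words in any finite set of letters
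converges. So there are $o(e^{L/8})$ such words with $\lambda\le L$. By the
second condition, each factor in the middle product is at most
$(rr')^{1/2}\min(r,r')^{1/2}$, where $r=r_{x_i}$ and $r'=r_{x_{i+1}}$. Hence
\begin{equation}\label{long}
e^{-\lambda}\le r_{x_1}^2\,r_{x_2}\cdots r_{x_n}\qquad(n\ge2).
\end{equation}

At stage $0$ take generators $a,b$ with $c_{a^{-1}}=-2$, $c_a=-1$,
$c_{b^{-1}}=i$ and $c_b=2i$. Give them a radius $r_0$ with
$4(2r_0)^{1/4}\le1/4$, and put $T=2\log(9/r_0)$. At stage $k\ge1$ choose a
large number $L_k>L_{k-1}+T+2$, where $L_0=0$. Let $N_k$ be the number of
cyclically reduced words in the earlier letters with $\lambda\le L_k+T$. Take
$N_k$ new generators $y$ of radius $r_k=e^{-L_k/2}$, with the centers $c_y$
equally spaced in $I_k=[4^{-k},2\cdot4^{-k}]$ and with $c_{y^{-1}}=c_y+1$.

Each of $I_k$ and $I_k+1$ is at a positive distance from all the centers, past
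or future, outside it. So the new letters contribute at most
$C_kN_ke^{-L_k/8}$ to any of the sums in (\ref{AB}), where $C_k$ does not
depend on $L_k$. Since $N_k=o(e^{L_k/8})$ as $L_k\to\infty$, we can make this
contribution at most $2^{-k-2}$. For the same reason we can ensure the second
condition in (\ref{AB}) for the new letters. The resulting limit set contains
at least three real points and a non-real point, so the group is neither
elementary nor Fuchsian.

Let $y$ be a generator of stage $k\ge1$. The elements $ya$ and $ay$ have real
coefficients. The axis of $ya$ joins $D_{a^{-1}}$ to $D_y$, and the axis of its
conjugate $ay$ joins $D_{y^{-1}}$ to $D_a$. Since
$c_{a^{-1}}<c_a<c_y<c_{y^{-1}}$, these axes cross. The equality in
(\ref{length}) shows that $ya$ has translation length at most $L_k+T$. We
obtain $N_k$ distinct non-simple closed geodesics of length at most $L_k+T$.
The ends of the axes of the elements $ya$ are bounded and at least $1$ apart,
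so all these geodesics meet the interior of a compact set $K$ independent of
$k$.

Finally we count all closed geodesics of length at most $L_k+T$. At most $N_k$
use only letters of earlier stages. None uses a letter of a stage $j>k$, since
its length would be at least $L_j-\log4$ by (\ref{length}) and (\ref{long}).
Each of the others is represented by a word $x_1\cdots x_n$ with $x_1$ of stage
$k$, and (\ref{long}) gives $r_{x_2}\cdots r_{x_n}\ge e^{-T}$. The number $C$
of sequences $x_2,\dots,x_n$ with this property, including the empty one, is
finite and independent of $k$. So there are at most $(2C+1)N_k$ closed
geodesics in all, and $\pi(L_k+T)\ge1/(2C+1)$ for every $k$. \done

\end{document}
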